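# Wave decay and horizon instability on general extremal black holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove energy decay and pointwise decay, up to and including the event horizon, for the scalar wave equation on a general class of stationary, asymptotically flat extremal black holes. The dimension is arbitrary and the horizon may be disconnected. Nothing is assumed about trapping, separability or field equations. The result covers all solutions when the stationary Killing field is timelike in the exterior, and axisymmetric solutions when there is an ergoregion. The rate is logarithmic, and it is sharp on a binary of extremal black holes. As a consequence, the instability theorems of Aretakis and of Lucietti–Reall, which assume decay along the horizon, become unconditional on this class. The class contains the four-dimensional Majumdar–Papapetrou spacetimes, the BMPV black holes, and the extremal Myers–Perry black holes in every dimension. The proof extends the horizon hierarchy of Fang–Giorgi–Wan to degenerate Killing horizons with no explicit model.

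## 1 Introduction

A black hole is extremal when its event horizon is a Killing horizon with zero surface gravity. Such horizons occur at the edge of many families of stationary solutions, and in all supersymmetric black holes. The first test of their stability is the behavior of solutions to
$$\Box_g\psi=0. \tag{1.1}$$

When the surface gravity is positive, there is a theory of (1.1) that does not depend on the form of the metric. The redshift estimate of Dafermos–Rodnianski [DR08] holds at every such horizon. Moschidis [Mos] and Gannot [Gan] proved logarithmic decay on general classes of these black holes, with arbitrary trapping. Both exclude extremal horizons. Moschidis [Mos, §1.4] raised the question of whether some weaker condition on the horizon would admit extremal examples.

The same gap affects the theory of instability. Aretakis [Are15] and Lucietti–Reall [LR] found a conserved charge on general extremal horizons. They deduced that transversal derivatives generically blow up, *provided that $\psi$ decays along the horizon*. To our knowledge, this hypothesis has been verified only within the Kerr–Newman family.

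This paper supplies the missing decay theorem.

**Theorem 1.1** (informal version of Theorem 3.1, Corollary 3.2 and Proposition 3.3). *Consider a stationary, asymptotically flat black hole exterior of dimension $n\ge4$, bounded by finitely many smooth degenerate Killing horizons. Let $\mathbb T$ be a torus of rotational symmetries, possibly trivial. Assume that the orbits of $\mathbb R\times\mathbb T$ are timelike in the exterior and degenerate exactly quadratically at the horizons.*

1. *For every $\mathbb T$-invariant solution of (1.1), the energy, the solution and all its derivatives tangent to the horizons decay faster than any power of $1/\log\tau$. The decay is uniform up to the horizons and null infinity.*
2. *For generic solutions, with no symmetry, the first transversal derivative does not decay along any horizon, and the second blows up near it. If the horizon has an $\mathrm{AdS}_2$ throat, the second derivative grows at least linearly on the horizon itself.*
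3. *The rate of energy decay cannot be improved within this class.*

The torus is trivial for the Majumdar–Papapetrou and BMPV spacetimes, so there part 1 concerns all solutions. For extremal Myers–Perry it is the full rotation torus. All of these examples have $\mathrm{AdS}_2$ throats.

**Remark 1.2** (Scope). We prove no decay for non-axisymmetric waves in the presence of an ergoregion. We need smooth horizons, which excludes most multi-centre solutions in dimension five and higher. On examples with unstable trapping the true rate should be polynomial.

There are three difficulties:

1. There is no redshift, and no explicit near-horizon metric from which to build a substitute.
2. Trapping may be stable, so a Morawetz estimate with finite loss of derivatives can fail.
3. The horizon need not admit angular vector fields that commute with the equation.

### 1.1 Previous results

Aretakis proved decay and instability on extremal Reissner–Nordström [Are11], and decay of axisymmetric waves on extremal Kerr [Are12]. Angelopoulos–Aretakis–Gajic [AAG] developed a hierarchy of weighted estimates at the Reissner–Nordström horizon, parallel to the $r^p$ method [DR10]. Gajic studied azimuthal modes on extremal Kerr under an integrability assumption [Gaj23], and charged fields on Reissner–Nordström [Gaj26].

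Our starting point is the work of Fang–Giorgi–Wan [FGW] on slowly rotating extremal Kerr–Newman. They observed that the hierarchy survives at a horizon that is not asymptotic to Reissner–Nordström, at the price of a smaller range of weights. They also used one member of the hierarchy as a degenerate redshift estimate. We take both ideas from them, but do not use their theorems.

Conservation laws on general extremal horizons are due to [Are15, LR]; see also [Mur] for higher dimensions.

Logarithmic decay under arbitrary trapping goes back to Burq [Bur]; see also [CV, RT, Mos, Gan]. The restriction to axisymmetric waves to avoid an ergoregion is used in [Mos]. On four-dimensional Majumdar–Papapetrou, (1.1) is equivalent to the wave equation on a product spacetime with several flat ends. Energy decay for that family is therefore within reach of [RT, Mos], and the new part is the pointwise control on the horizons.

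Logarithmic lower bounds from stable trapping appear in [HS, Kei]. Stable photon orbits around extremal binaries were found in [DS].

### 1.2 Sketch of the proof

**The hierarchy.** After conformal compactification, null infinity is itself a degenerate Killing horizon (compare [GGP, ACD]). Near every boundary component we bring the equation to the form $2\partial_v\partial_ru+\widetilde Lu=0$. Here $\widetilde L$ is built from vector fields tangent to the boundary.

The bulk term of the multiplier $r\partial_r$ is, to leading order, the principal symbol of $\widetilde L$. Its positivity is precisely our geometric hypothesis. Positivity persists for $r^{1+\alpha}\partial_r$ when $|\alpha|$ is small.

For higher derivatives we reverse the order of commutation in [FGW]. Commuting first with $r\partial_r$ produces an error of good sign. The resulting control then absorbs the errors from arbitrary angular fields.

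**Trapping.** The member $\alpha=0$ bounds a fixed-frequency solution near the boundary by its size on a compact set. Carleman estimates bound that size by the flux through null infinity, with a loss exponential in the frequency. No Carleman estimate is needed at the horizons. This gives logarithmic decay of the energy.

**Decay on the horizon.** A logarithmic rate is too slow to integrate the interior error terms of the hierarchy over all time. Instead we use a member $\alpha<0$ to show that the near-horizon region forgets its past at a polynomial rate. We combine this with a uniform bound for the time integral of the solution, a device going back to Wald [Wal].

### 1.3 Outline of the paper

- Section 2 defines the class of spacetimes and reduces the equation.
- Section 3 states the main theorem and derives the instability.
- Section 4 proves the hierarchy.
- Section 5 proves integrated local energy decay at bounded frequencies.
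- Section 6 proves the main theorem.
- The appendices treat the examples and sharpness.

## 2 Preliminaries

### 2.1 Admissible extremal black holes

Let $X$ be a compact connected manifold of dimension $n-1\ge3$, with interior $X^\circ$. Its boundary components are $S_0=\mathbb S^{n-2}$ and $S_1,\dots,S_N$, with $N\ge1$. A torus $\mathbb T$, possibly trivial, acts on $X$ with generators $\Phi_i$. "Invariant" means $\mathbb T$-invariant.

Fix an invariant boundary defining function $\rho$. Fix an invariant smooth function $\Omega$, positive away from $S_0$, equal to $\rho$ near $S_0$ and to $1$ near the other components.

A *b-vector field* is a smooth vector field on $X$ tangent to $\partial X$. Near the boundary these are spanned by $\rho\partial_\rho$ and angular fields. Their products of length at most $k$ span $\mathrm{Diff}_b^k$, and their tensor products span the *b-tensors*. We write $|\xi|_b$ for the norm of a covector defined by a fixed positive definite b-tensor.

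Put $\mathcal M=\mathbb R_\tau\times X$ and $T=\partial_\tau$. Let $g$ be a Lorentzian metric, preserved by $T$ and $\mathbb T$, such that $\bar g=\Omega^2g$ extends to a smooth Lorentzian metric on $\mathcal M$. Write
$$\bar g^{-1}=-a\,T\otimes T+T\otimes Z+Z\otimes T+G_0,$$
where $a$, $Z$ and $G_0$ are a function, a vector field and a symmetric tensor on $X$.

**Definition 2.1.** The triple $(\mathcal M,g,\mathbb T)$ is *admissible* if the following hold.

- **(A1)** $a>0$ on $X$, and $Z\rho>0$ on $\partial X$.
- **(A2)** Near $S_0$ we have $Z\rho=1+O(\rho)$ and $G_0=(\rho\partial_\rho)^2+\mathring\gamma^{-1}+\rho G'$. Here $\mathring\gamma$ is the round metric and $G'$ is a b-tensor.
- **(A3)** For $j\ge1$, $\mathcal H_j=\mathbb R\times S_j$ is a degenerate Killing horizon. Its generator is $K_j=T+\Xi_j$, with $\Xi_j$ a constant linear combination of the $\Phi_i$.
- **(A4)** There is $c>0$ such that $G_0(\xi,\xi)\ge c|\xi|_b^2$ for every $\xi\in T^*X^\circ$ annihilating all the $\Phi_i$.

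Condition (A1) says that the slices $\{\tau=\mathrm{const}\}$ are spacelike and end on the future boundary. Condition (A2) is asymptotic flatness. In the interior, (A4) says that some combination of $T$ and the $\Phi_i$ is timelike at each point. For trivial $\mathbb T$, it says that $-g(T,T)$ is positive and comparable to $\rho^2$ near the horizons.

**Definition 2.2.** The horizon $\mathcal H_j$ has an *$\mathrm{AdS}_2$ throat* if, for some choice of $\rho$ and some constant $\kappa>0$,
$$g^{-1}(d\rho,d\rho)=\kappa z\rho^2+O(\rho^3),\qquad \Box_g\rho=2\kappa z\rho+O(\rho^2),\qquad z:=Z\rho|_{S_j}. \tag{2.1}$$

This holds for the $SO(2,1)$-symmetric near-horizon geometries of [KLR]. It corresponds to the hypothesis of [LR, Lemma 2].

### 2.2 The wave equation

Write the volume density of $\bar g$ as $d\tau\,\mu$. Divergences on $X$ are taken with respect to $\mu$. Set
$$\phi_*=\Omega^{1-n/2},\qquad \phi=\phi_*\psi,\qquad V=\phi_*^{-1}\Box_{\bar g}\phi_* .$$
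Then $\Box_g\psi=\Omega^{1+n/2}(\Box_{\bar g}-V)\phi$. The potential $V$ is smooth and vanishes near the horizons. By (A2), it equals $(n-2)(n-4)/4\ge0$ on $S_0$.

The boundary of $\mathcal M$ is null, and future causal curves can only leave through it. Hence data $(\phi,T\phi)|_{\tau=0}\in C^\infty(X)^2$ determine a unique smooth solution on $[0,\infty)\times X$. All our solutions are of this kind.

**Lemma 2.3** (Reduction). *There is an invariant positive definite b-tensor $G$, equal to $G_0$ near $S_0$, such that on invariant functions $\Box_{\bar g}-V$ agrees with*
$$\mathcal P=-aT^2+(2Z+\operatorname{div}Z)T+L,\qquad Lu=\operatorname{div}(G\,du)-Vu .$$

*Proof.* On $\mathcal H_j$ we have $\nabla\rho=zK_j$, so $G_0(d\rho,\cdot)=z\,\Xi_j$ there. Since $K_j\rho=0$ everywhere, we also have $g^{-1}(d\rho,d\rho)=-z^2g(K_j,K_j)+O(\rho^2)$. By degeneracy this is $O(\rho^2)$.

Let $\chi_j$ be an invariant cutoff near $S_j$. It follows that
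$$G_1=G_0-\sum_j\chi_j\,(Z\otimes\Xi_j+\Xi_j\otimes Z)$$
is a b-tensor. By (A4), it is positive on nonzero b-covectors annihilating the $\Phi_i$. This includes covectors over the boundary, since in an invariant collar they are limits of interior ones.

By compactness, $G=G_1+C\chi\sum_i\Phi_i\otimes\Phi_i$ is positive definite for large $C$. Here $\chi$ is an invariant cutoff that vanishes near $S_0$ and equals $1$ outside a neighborhood where $G_1>0$. The added terms do not change $\operatorname{div}(G\,du)$ for invariant $u$, because $\operatorname{div}\Phi_i=0$ and all coefficients are invariant. ∎

From now on we study $\mathcal P$, on all functions. In the frequency domain it becomes
$$P(\omega)=e^{i\omega\tau}\mathcal Pe^{-i\omega\tau}=a\omega^2-i\omega(2Z+\operatorname{div}Z)+L .$$

### 2.3 Normal form at the boundary

Let $S$ be any boundary component, with area density $dA=|\iota_Z\mu|$.

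**Lemma 2.4.** *Near $\mathbb R\times S$ there are coordinates $(v,r,x)$ and a smooth function $m(r,x)>0$, with $m(0,x)=1$, such that*
$$m^{1/2}\mathcal Pm^{-1/2}=\widetilde{\mathcal P}:=2\partial_v\partial_r+\widetilde L,$$
$$\widetilde Lu=\partial_r(r^2A\,\partial_ru+r\,hu)+\operatorname{div}_S(r\,\partial_ru\;h+\gamma^{-1}d_xu)-\widetilde Vu .$$
*Here $r$ is a boundary defining function, and $v=\tau+\beta$ with $\beta$ a smooth function on $X$ vanishing on $S$. The function $A$, the vector field $h$ and the metric $\gamma$ on $S$ depend smoothly on $r$. They satisfy $|h|_\gamma^2<A$, and $\widetilde V=V+O(r)$.*

*Proof.* Solve the eikonal equation $-a+2Z\beta+G(d\beta,d\beta)=0$ with $\beta|_S=0$. This problem is noncharacteristic because $Z\rho>0$. Choose $(r,x)$ so that $Z+G\,d\beta=\partial_r$, with $r=0$ on $S$.

In these coordinates the principal part of $\mathcal P$ is $2\partial_v\partial_r+G$, where $G=A(r\partial_r)^2+2(r\partial_r)h+\gamma^{-1}$. Positivity of $G$ gives $|h|_\gamma^2<A$.

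Write $\mu=m\,dr\,dA$. Conjugation by $m^{1/2}$ replaces $\mu$ by $dr\,dA$ and adds $m^{-1/2}\operatorname{div}_{dr\,dA}(G\,dm^{1/2})$ to the potential. This term is $O(r)$, because $m-1=O(r)$ and $G$ is a b-tensor. ∎

The construction is invariant, so $v$ is also an optical function for $\bar g$. Near a horizon we set $Y=\nabla v$, the usual affinely parametrized null transversal. On invariant functions $Y=\partial_r$. Moreover $\partial_r\log m=\Box_gv$.

### 2.4 Energy identity and Hardy inequality

Let $\|u\|_0$ be the norm of $L^2(X,\mu)$, and let $\|u\|_1^2=\int(|du|_b^2+|u|^2)\mu$ define the space $H_b^1$.

Throughout, $\chi_\delta=\chi(\rho/\delta)$, with $\chi$ nondecreasing, $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Since $|d\chi_\delta|_b\le C$, the space $C_c^\infty(X^\circ)$ is dense in $H_b^1$.

**Lemma 2.5.** *The form $q(u)=\int\big(G(du,d\bar u)+V|u|^2\big)\mu$ satisfies $q(u)\ge c\|u\|_1^2$.*

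*Proof.* Let $u\in C_c^\infty(X^\circ)$ and $w=u/\phi_*$. Since $L\phi_*=0$, we have $q(u)=\int\phi_*^2\,G(dw,d\bar w)\mu$.

Near $S_0$, Hardy's inequality gives
$$\int_0^{\rho_0}\rho^{2-n}|w|^2d\rho\le C\int_0^{\rho_0}\rho^{2-n}|\rho\partial_\rho w|^2d\rho,$$
because $2-n<-1$. So $q$ controls the $L^2$ norm of $u$ near $S_0$. By Poincaré's inequality and connectedness, it controls that norm on compact subsets of $X^\circ$.

Near the horizons, use $\int_0^\infty|f|^2d\rho\le4\int_0^\infty|\rho f'|^2d\rho$ on a cutoff of $u$. Thus $\|u\|_0^2\le Cq(u)$, and the lemma follows because $V$ is bounded. ∎

Define the energy $E[\phi]=\int a|T\phi|^2\mu+q(\phi)$. It is comparable to $\|T\phi\|_0^2+\|\phi\|_1^2$. For smooth $\phi$,
$$\frac d{d\tau}E[\phi]+2\int_{\partial X}|T\phi|^2dA=-2\operatorname{Re}\int_X\mathcal P\phi\;\overline{T\phi}\;\mu . \tag{2.2}$$

The operator $L$ is elliptic in $X^\circ$. Hence, for solutions, each $C^l$ norm on a compact subset of $X^\circ$ is bounded by finitely many of the quantities $E[T^i\phi]^{1/2}$.

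## 3 Main theorem

### 3.1 Statement of the main theorem

We measure the data in the ordinary Sobolev norms of $X$:
$$\mathcal D_s=\|\phi(0)\|_{H^{s+1}(X)}+\|T\phi(0)\|_{H^s(X)} .$$

**Theorem 3.1.** *Let $(\mathcal M,g,\mathbb T)$ be admissible. Let $\psi$ be an invariant solution of (1.1), and put $\phi=\Omega^{1-n/2}\psi$. Then the following hold for all $\tau\ge0$ and all integers $s\ge0$.*

1. *$E[\phi](\tau)^{1/2}\le C_s\,(\log(2+\tau))^{-s}\,\mathcal D_s$.*
2. *$\int_0^\infty\int_{\partial X}|\phi|^2\,dA\,d\tau\le C\,\mathcal D_0^2$.*
3. *For all $i,k\ge0$ and $B\in\mathrm{Diff}_b^k$ there is $s'$ such that*
$$\sup_X|T^iB\phi(\tau)|\le C\,(\log(2+\tau))^{-s}\,\mathcal D_{s'} .$$

*The constants do not depend on $\psi$.*

The proof is given in Section 6.

### 3.2 Applications: blow-up and sharpness

Fix a horizon section $S=S_j$. For $w\in C^\infty(S)$ we have $\widetilde L(r^sw)=r^sL_sw+O(r^{s+1})$, where, with coefficients evaluated at $r=0$,
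$$L_sw=s(s+1)Aw+(s+1)\,hw+s\operatorname{div}_S(wh)+\operatorname{div}_S(\gamma^{-1}dw),\qquad L_s^*=L_{-1-s}.$$

The principal eigenfunction $\Gamma$ of $L_0^*$ is positive and unique up to scale, hence invariant. Its eigenvalue is zero, as integration over $S$ shows. This is [LR, Lemma 0]. The horizon charge of [Are15, LR] is
$$H_j[\psi]=\int_S\Gamma\,\big(Y\psi+\tfrac12(\Box_gv)\psi\big)\,dA .$$
It is a nonzero continuous linear functional of the data. So $H_j\ne0$ for all $j$ on an open dense set of data.

**Corollary 3.2** (Aretakis instability). *Let $(\mathcal M,g,\mathbb T)$ be admissible. Let $\psi$ be any solution of (1.1), invariant or not, with $H_j[\psi]\ne0$. Then, as $v\to\infty$:*

1. *$\int_S\Gamma\,Y\psi\,dA\to H_j[\psi]$ along $\mathcal H_j$.*
2. *For every $s$ and every small $r_1>0$, $\;(\log v)^{-s}\sup_{r\le r_1,\,x\in S}|Y^2\psi(v,r,x)|\to\infty$.*
3. *If $\mathcal H_j$ has an $\mathrm{AdS}_2$ throat, one may take $\Gamma=1/z$. Then, on $\mathcal H_j$,*
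$$\int_S\Gamma^2\,Y^2\psi\,dA=-\kappa H_j[\psi]\,v+O(v^{1/2}).$$

*Proof.* Averaging over $\mathbb T$ commutes with $Y$, preserves the integrals above and does not increase suprema. We may therefore assume that $\psi$ is invariant.

Expand $m^{1/2}\psi=u_0+ru_1+r^2u_2+O(r^3)$. The terms of order zero and one in the equation are
$$2\partial_vu_1+L_0u_0=0,\qquad 4\partial_vu_2+L_1u_1+Ru_0=0, \tag{3.1}$$
where $R$ is a differential operator on $S$. The first equation shows that $H_j=\int\Gamma u_1\,dA$ is conserved. By Theorem 3.1, $u_0\to0$ uniformly. This proves 1.

For 2, let $U(r)=\int_S\Gamma\,\psi(v,r,\cdot)\,dA$. Taylor's formula gives
$$|U'(0)|\le2\delta^{-1}\sup|U|+\delta\sup|U''|\qquad(0<\delta\le r_1).$$
Take $\delta=4\sup|U|/|U'(0)|$, which is small for large $v$. Then $\sup|U''|\ge|U'(0)|^2/(8\sup|U|)$. Now use part 1 and Theorem 3.1(3).

For 3, note that (2.1) gives $L\rho^s=\kappa s(s+1)z\rho^s+O(\rho^{s+1})$. Since $\rho=zr+O(r^2)$, we get $L_s(z^s)=\kappa s(s+1)z^{s+1}$. The cases $s=-1$ and $s=-2$ show that $\Gamma=1/z$ solves $L_0^*\Gamma=0$ and that $L_1^*\Gamma^2=2\kappa\Gamma$.

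By Theorem 3.1(2), the time integral of $u_0$ against any smooth function on $S$ is $O(v^{1/2})$. So (3.1) gives
$$2\int\Gamma^2u_2\,dA=-\kappa H_jv+O(v^{1/2}),\qquad \int wu_1\,dA=O(v^{1/2})\quad\text{for all }w\in C^\infty(S).$$
Finally, on the horizon $Y^2\psi-2u_2$ is a linear combination of $u_0$ and $u_1$ with smooth coefficients. ∎

**Proposition 3.3** (Examples and sharpness). *The following spacetimes are admissible, and their horizons have $\mathrm{AdS}_2$ throats:*

- *four-dimensional Majumdar–Papapetrou with any number of centres, with $\mathbb T$ trivial;*
- *BMPV throughout the causal range of angular momenta, with $\mathbb T$ trivial;*
- *extremal Myers–Perry in any dimension, with $\mathbb T$ the full rotation torus.*

*On Majumdar–Papapetrou with two masses $M$ at coordinate distance $M$, for every $s\geq1$ and all large $\tau$,*
$$\sup_{\mathcal D_s\le1}E[\phi](\tau)^{1/2}\ge c_s(\log\tau)^{-s}.$$

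The proof is given in Appendices A and B.

## 4 The boundary hierarchy

We work on a collar $[0,r_0]\times S$ of any boundary component, in the coordinates of Lemma 2.4. Put $D=r\partial_r$ and $\langle u,u'\rangle_\alpha=\int r^\alpha u\,\overline{u'}\,dr\,dA$. Let $\|u\|_{k,\alpha}$ be the corresponding norm of $u$ and its b-derivatives of order at most $k$. Set
$$\alpha_*=\min_S\big(1-|h|_\gamma^2/A\big)^{1/2}\in(0,1].$$

### 4.1 The multiplier

**Lemma 4.1.** *Let $|\alpha|<\alpha_*$, and let $r_0$ be small. If $u$ is smooth and vanishes at $r=r_0$, then*
$$\operatorname{Re}\langle\widetilde Lu,Du\rangle_\alpha\ge c\|u\|_{1,\alpha}^2 .$$

*Proof.* Integration by parts gives
$$\begin{aligned}2\operatorname{Re}\langle\widetilde Lu,Du\rangle_\alpha={}&\int r^\alpha\Big[(1-\alpha)A|Du|^2+2\operatorname{Re}(hu\,\overline{Du})+(1+\alpha)\big(|d_xu|_\gamma^2+\widetilde V|u|^2\big)\Big]dr\,dA\\&+r_0^{1+\alpha}\int_{r=r_0}A|Du|^2dA+O(r_0)\|u\|_{1,\alpha}^2 .\end{aligned}$$
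There is no term at $r=0$, because $\alpha>-1$.

The quadratic form in $(Du,d_xu)$ is positive definite exactly when $(1-\alpha^2)A>|h|_\gamma^2$. This holds for small $r_0$. Also $\widetilde V\ge-Cr$. Hardy's inequality $\|u\|_{0,\alpha}\le\frac2{1+\alpha}\|Du\|_{0,\alpha}$ supplies the zeroth-order term and absorbs the errors. ∎

The member $\alpha=0$ will play the role of the redshift estimate.

**Proposition 4.2.** *There is a compact set $\mathcal K\subset X^\circ$ with the following property. If $0\le\operatorname{Im}\omega\le1$, $u\in H_b^1$ and $P(\omega)u=f\in L^2$, then*
$$\|u\|_1\le C\langle\omega\rangle^2\big(\|f\|_0+\|u\|_{H^1(\mathcal K)}\big).$$

*Proof.* By elliptic regularity, $u\in H^2_{\rm loc}(X^\circ)$. In each collar let $\tilde u=\chi(r)\,m^{1/2}e^{i\omega\beta}u$, where $\chi=1$ near $0$ and $\chi=0$ near $r_0$. Then
$$(-2i\omega\partial_r+\widetilde L)\tilde u=\tilde f,\qquad \|\tilde f\|_{0,0}\le C\|f\|_0+C\langle\omega\rangle\|u\|_{H^1(\mathcal K)} .$$

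Pair this equation with $\chi(r/\delta)D\tilde u$, where now $\chi$ is the cutoff of Section 2.4, and take real parts. The first term contributes $2\operatorname{Im}\omega\int\chi(r/\delta)\,r|\partial_r\tilde u|^2\ge0$.

The second term is computed as in Lemma 4.1. Derivatives of the cutoff produce errors bounded by $\int_{r\le2\delta}(|d\tilde u|_b^2+|\tilde u|^2)$, which tends to $0$ with $\delta$. Hence $\|\tilde u\|_{1,0}\le C\|\tilde f\|_{0,0}$. Removing the factor $e^{i\omega\beta}$ costs one more power of $\langle\omega\rangle$. ∎

### 4.2 Higher derivatives

Let $F$ be smooth on $\mathbb R_v\times[0,r_0]\times S$ and zero for $v\ll0$. The level sets of $\tau$ are spacelike, $r=r_0$ is timelike, and $r=0$ is an outflow boundary. So the problem
$$\widetilde{\mathcal P}u=F,\qquad u|_{r=r_0}=0,\qquad u=0\ \text{ for }v\ll0$$
has a unique smooth solution. We denote it by $\mathcal GF$.

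**Proposition 4.3.** *Let $\alpha$ and $r_0$ be as in Lemma 4.1, and let $u=\mathcal GF$. For all $k\ge0$ and all $v_1$,*
$$\int_{v=v_1}r^{1+\alpha}|\partial_ru|^2\,dr\,dA+\int_{-\infty}^{v_1}\|u\|_{k+1,\alpha}^2\,dv\le C_k\sum_{i\le k}\int_{-\infty}^{v_1}\|\partial_v^iF\|_{k,\alpha}^2\,dv .$$

*Proof.* We omit the index $\alpha$, and all integrals in $v$ run over $(-\infty,v_1]$. Let $u'$ be smooth and vanish at $r=r_0$ and for $v\ll0$. Lemma 4.1 gives
$$\int_{v=v_1}r^{1+\alpha}|\partial_ru'|^2+c\int\|u'\|_1^2\,dv\le\operatorname{Re}\int\langle\widetilde{\mathcal P}u',Du'\rangle\,dv . \tag{4.1}$$
This proves the case $k=0$. Let $k\ge1$ and assume the lower cases.

*Step 1: localization.* Apply the case $k=0$ to $\partial_v^iu$ for $i\le k$. Then use Dirichlet elliptic estimates for $\widetilde Lu=F-2\partial_r\partial_vu$. On $\{r\ge\delta\}$ this controls $u$ in $H^{k+1}$ and $\partial_vu$ in $H^k$, for any fixed $\delta>0$.

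After a cutoff, it suffices to treat $u$ supported in $r\le2\delta$, for one small $\delta$, and to prove $\int\|u\|_{k+1}^2\le CR$. Here
$$R=\int\big(\|\widetilde{\mathcal P}u\|_k^2+\|u\|_k^2\big)\,dv .$$

Let $W^I$ denote products of a finite family of vector fields spanning $TS$. Set
$$N_j=\sum_{|I|=k-j}\int\|D^jW^Iu\|_1^2\,dv,\qquad N=R+\sum_{j=0}^kN_j .$$
Then $\int\|u\|_{k+1}^2\le CN$. The constants below do not depend on $\delta$.

*Step 2: radial commutation.* We have $\partial_rD=(D+1)\partial_r$ and $[\widetilde L,D]\in r\,\mathrm{Diff}_b^2$. Hence $u'=D^ku$ satisfies
$$\widetilde{\mathcal P}u'=(D+1)^k\widetilde{\mathcal P}u-k\widetilde LD^{k-1}u+r\,\mathrm{Diff}_b^{k+1}u+\mathrm{Diff}_b^ku .$$
The second term has a good sign. Indeed, the adjoint of $D$ is $-D-1-\alpha$, so
$$\begin{aligned}\operatorname{Re}\langle\widetilde LD^{k-1}u,Du'\rangle&=-\operatorname{Re}\langle\widetilde Lu',u'\rangle+O(\|u\|_{k+1}\|u\|_k)\\&=\int r^\alpha G(du',d\bar u')\,dr\,dA+O(\|u\|_{k+1}\|u\|_k).\end{aligned}$$
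Therefore (4.1) gives $N_k\le C\delta N+C(NR)^{1/2}$.

*Step 3: angular commutation.* Let $u'=D^jW^Iu$ with $|I|=k-j\ge1$. Then
$$\widetilde{\mathcal P}u'=(D+1)^jW^I\widetilde{\mathcal P}u+\mathrm{Diff}_b^{k+1}u .$$
The error is not small. However, the multiplier $Du'$ is an angular derivative of some $D^{j+1}W^{I'}u$ with $|I'|=|I|-1$. Thus (4.1) gives $N_j\le C(NN_{j+1})^{1/2}$.

*Step 4: conclusion.* Put $\varepsilon=\delta+(R/N)^{1/2}$. Descending from $j=k$, we obtain $N_j/N\le C\varepsilon^{2^{-k}}$ for every $j$. Since $R/N+\sum_jN_j/N=1$, it follows that $\varepsilon\ge c_k>0$. Taking $\delta=c_k/2$ gives $N\le CR$. ∎

### 4.3 Decay in the collar

Fix $\alpha\in(-\alpha_*,0)$ and put $\eta=|\alpha|/2$.

**Proposition 4.4.** *Let $F$ be supported in $0\le v\le2$, and let $u=\mathcal GF$. Then $u=0$ for $v\le0$. For each $B\in\mathrm{Diff}_b^k$ there is $l$ such that*
$$|Bu|+\langle v\rangle|B\partial_vu|\le C\langle v\rangle^{-\eta}\|F\|_{C^l}.$$

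*Proof.* The first claim follows from Proposition 4.3.

Let $\mathcal X$ be the space of smooth functions, zero for $v\le0$, all of whose derivatives $\partial_v^i\mathrm{Diff}_b^k$ lie in $L^2(r^\alpha dv\,dr\,dA)$. By Proposition 4.3, $\mathcal G$ maps $\mathcal X$ to itself continuously. The identity
$$\widetilde{\mathcal P}(v\partial_vu)=(v\partial_v+1)\widetilde{\mathcal P}u-\widetilde Lu$$
shows by induction that $(v\partial_v)^iu\in\mathcal X$ for every $i$.

From here on, each constant contains a factor $\|F\|_{C^l}$. Sobolev's inequality on dyadic intervals in $v$ gives $\|\partial_v^iu(v)\|_{k,\alpha}\le C\langle v\rangle^{-i-1/2}$. Since $2\partial_r\partial_vu=F-\widetilde Lu$, we get for every $k$
$$\|\partial_vu\|_{k,\alpha}\le C\langle v\rangle^{-3/2},\qquad \|\partial_r\partial_vu\|_{k,\alpha}\le C\langle v\rangle^{-1/2}.$$

For a function $w(r)$ and $0<r_1\le r_0$,
$$\sup|w|\le Cr_1^{-(1+\alpha)/2}\|w\|_{1,\alpha}+Cr_1^{(1-\alpha)/2}\|w'\|_{0,\alpha}.$$
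The first term bounds $w$ on $[r_1,r_0]$, and the second bounds $\int_0^{r_1}|w'|$.

Take $r_1=r_0/\langle v\rangle$ and use Sobolev's inequality on $S$. This gives $|B\partial_vu|\le C\langle v\rangle^{-1+\alpha/2}$. As $Bu\to0$ in $L^2$, integrating from $v=\infty$ gives the bound on $Bu$. ∎

## 5 Integrated local energy decay

The goal of this section is the following estimate.

**Proposition 5.1.** *There is $C$ such that for every $\Lambda\ge1$ there is $\epsilon_\Lambda>0$ with the following property. If $|\operatorname{Re}\omega|\le\Lambda$, $0\le\operatorname{Im}\omega\le\epsilon_\Lambda$, $u\in H_b^1$ and $P(\omega)u\in L^2$, then*
$$\|u\|_1\le Ce^{C\Lambda}\|P(\omega)u\|_0 .$$

The Carleman method is the standard one of [LeR, Bur, CV]. Our weights at infinity are in the spirit of [Dat].

Until Section 5.4, fix $\sigma_0>0$, on which the constants may depend. Let $u\in H_b^1$ solve $P(\sigma)u=f\in L^2$, with $\sigma$ real and $|\sigma|\ge\sigma_0$.

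Call an open set $\mathcal O\Subset X^\circ$ *controlled* if for every $b>0$ there is $C_b$ such that, for all such $\sigma$ and $u$,
$$\|u\|_{H^1(\mathcal O)}\le e^{-b\langle\sigma\rangle}\|u\|_1+e^{C_b\langle\sigma\rangle}\|f\|_0 .$$

### 5.1 Two identities

Take the imaginary part of $\int\chi_\delta\,\bar uP(\sigma)u\,\mu$. The contribution of $L$ tends to zero with $\delta$, because $u\in H_b^1$. We obtain the flux bound
$$\limsup_{\delta\to0}\ |\sigma|\int(Z\chi_\delta)|u|^2\mu\le\|f\|_0\|u\|_0 . \tag{5.1}$$

On $X^\circ$ define a one-form $\theta$ by $G\theta=Z$. Set
$$\mathcal N=a+G(\theta,\theta),\qquad \hat g=\mathcal NG^{-1},\qquad \nu=\mathcal N\mu,\qquad \nabla^\sigma=d-i\sigma\theta .$$
In this section, gradients and norms refer to $\hat g$, and divergences and integrals refer to $\nu$. Let $\Delta$ and $\Delta^\sigma$ be the Laplacians formed from $d$ and $\nabla^\sigma$. Completing the square gives $\mathcal N^{-1}P(\sigma)=\Delta^\sigma+\sigma^2-V/\mathcal N$. For a real weight $\varphi$,
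$$P_\varphi:=e^\varphi\mathcal N^{-1}P(\sigma)e^{-\varphi}=\Delta^\sigma+Q-2\nabla^\sigma_{\nabla\varphi}-\Delta\varphi-V/\mathcal N,\qquad Q=\sigma^2+|\nabla\varphi|^2 .$$

Let $\mathsf M=2\nabla_J^\sigma+\varkappa$, with $J$ a real vector field and $\varkappa$ a real function. Assume that $U$ or $(J,\varkappa)$ has compact support. Integration by parts gives
$$\begin{aligned}-\operatorname{Re}\int(\Delta^\sigma+Q)U\;\overline{\mathsf MU}=\int\Big[&2\operatorname{Re}\nabla J(\nabla^\sigma U,\overline{\nabla^\sigma U})+(\varkappa-\operatorname{div}J)|\nabla^\sigma U|^2\\&+\big(\operatorname{div}(QJ)-\varkappa Q\big)|U|^2+\mathcal R\Big],\end{aligned} \tag{5.2}$$
where $|\mathcal R|\le C(|\sigma||d\theta||J|+|d\varkappa|)\,|U||\nabla^\sigma U|$.

### 5.2 Control from null infinity

Near $S_0$ put $y=1/\rho$.

**Lemma 5.2.** *For large $y_0$, the set $\{3y_0<y<4y_0\}$ is controlled.*

*Proof.* By (A2), $\theta+dy$ is a smooth b-form, and $\rho^2\mathcal N$ is smooth and equal to $1$ on $S_0$. So $\hat g=dy^2+y^2\mathring\gamma$ and $\nu=dy\,d\mathring\gamma$, up to relative errors $O(1/y)$ that gain a factor $1/y$ when differentiated. Hence
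$$\begin{gathered}|\nabla y|^2=1+O(y^{-1}),\qquad \nabla^2y=y^{-1}(\hat g-dy^2)+O(y^{-2}),\\ |\Delta y|+|d\theta|+|V/\mathcal N|=O(y^{-2}).\end{gathered} \tag{5.3}$$

*Step 1: the weights.* Given $b\ge1$, let $R=\max\{y_0,\,17(12b^2)^{3/2}\}$ and $\vartheta=y/(y+R)$. Define
$$w=y(1-\vartheta),\qquad \varphi'=b|\sigma|\,y^{-1/3}(1-\vartheta),\qquad \varphi(2y_0)=0 .$$
Then $w\le R$, $\varphi\le C_b|\sigma|$ and $|\varphi''|\le2\varphi'/y$. Moreover
$$w'=(1-\vartheta)^2\le\frac wy,\qquad \frac w{y^2}=\Big(\frac1y+\frac1R\Big)w',\qquad (w\varphi'^2)'=(1-\vartheta)\big(\tfrac13-3\vartheta\big)\varphi'^2 .$$

If $\vartheta\le1/18$, the last expression is at least $w'\varphi'^2/6$. If $\vartheta\ge1/18$, then $y\ge R/17$, so $\varphi'^2\le\sigma^2w'/12$ and $|(w\varphi'^2)'|\le\sigma^2w'/4$. In both cases
$$\big(w(\sigma^2+\varphi'^2)\big)'\ge\tfrac16\,w'(\sigma^2+\varphi'^2). \tag{5.4}$$

*Step 2: positivity.* Let $U=e^\varphi\chi(y/y_0)u$, where $\chi$ is the cutoff of Section 2.4. Write
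$$U_y=\nabla^\sigma_{\nabla y}U,\qquad \mathfrak e=|\nabla^\sigma U|^2+(\sigma^2+\varphi'^2)|U|^2 .$$
Use (5.2) with $J=\chi_\delta w\nabla y$ and $\varkappa=0$. By (5.3), (5.4) and $w/y\ge w'$,
$$-\operatorname{Re}\int P_\varphi U\,\overline{\mathsf MU}\ge\int\chi_\delta\Big[\frac{w'}6\mathfrak e+4w\varphi'|U_y|^2-C\frac{w\varphi'}y|U||U_y|-C\frac w{y^2}\mathfrak e\Big]-C\int w|\partial_y\chi_\delta|\,\mathfrak e ,$$
with $C$ independent of $b$.

The third term in brackets is bounded by the second plus $Cwy^{-2}\varphi'|U|^2$. Also $\varphi'|U|^2\le\mathfrak e/\sigma_0$. Since $w/y^2\le2w'/y_0$, all these errors are absorbed when $y_0$ is large, independently of $b$. Using $w^2/w'=y^2$, we obtain
$$\int\chi_\delta\,w'\mathfrak e\le C\int y^2|P_\varphi U|^2+C\int w|\partial_y\chi_\delta|\,\mathfrak e . \tag{5.5}$$

*Step 3: the right-hand side.* We have $y^2\mathcal N^{-2}\nu\le C\mu$, and $\varphi\le0$ on the support of $\chi'(y/y_0)$. So the first term in (5.5) is at most $e^{C_b\langle\sigma\rangle}\|f\|_0^2+C\langle\sigma\rangle^2\|u\|_1^2$.

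For large $y$ we have $\mathfrak e\le Ce^{2\varphi}(\rho^2|du|_b^2+\sigma^2|u|^2)$. By (5.1), the upper limit of the second term as $\delta\to0$ is at most $e^{C_b\langle\sigma\rangle}\|f\|_0\|u\|_0$.

On $\{3y_0<y<4y_0\}$ we have $w'\ge1/25$ and $\varphi\ge cb|\sigma|$, with $c$ independent of $b$. Therefore
$$e^{2cb|\sigma|}\|u\|_{H^1(3y_0<y<4y_0)}^2\le C\langle\sigma\rangle^2\|u\|_1^2+e^{C_b\langle\sigma\rangle}\|f\|_0^2 .$$
Since $b$ is arbitrary and $|\sigma|\ge\sigma_0$, the lemma follows. ∎

### 5.3 Propagation through the interior

**Lemma 5.3.** *Every open set $\mathcal O\Subset X^\circ$ is controlled.*

*Proof. Step 1: a local estimate.* Let $d$ be the $\hat g$-distance from a point. Work on a compact annulus where $d$ is smooth and $|\nabla^2d|\le C_0$. Put
$$C_1=2C_0+1,\qquad \varphi_0=e^{-C_1d},\qquad \varphi=\lambda\varphi_0,\qquad J=\nabla\varphi_0,\qquad \varkappa=\Delta\varphi_0+C_1^2\varphi_0 .$$
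In (5.2), the gradient terms are at least $C_1\varphi_0|\nabla^\sigma U|^2$. The coefficient of $|U|^2$ is
$$JQ-C_1^2\varphi_0Q\ge\lambda^2C_1^3\varphi_0^3-C_1^2\varphi_0\sigma^2 .$$
Moreover $P_\varphi=\Delta^\sigma+Q-\lambda\mathsf M+O(\lambda)$, where the last term is a function.

So, for $\lambda\ge C\langle\sigma\rangle$ and $U$ supported in the annulus,
$$-\operatorname{Re}\int P_\varphi U\,\overline{\mathsf MU}\ge c\int\big(|\nabla^\sigma U|^2+\lambda^2|U|^2+\lambda|\mathsf MU|^2\big).$$
It follows that
$$\|\nabla^\sigma U\|_{L^2}+\lambda\|U\|_{L^2}\le C\|P_\varphi U\|_{L^2}. \tag{5.6}$$

*Step 2: connectedness.* Let $\mathcal O_*$ be the union of all controlled sets. It is open, and nonempty by Lemma 5.2. Let $p\in X^\circ$ lie in its closure.

Choose $\varrho$ small compared with the injectivity radius near $p$. Choose $p'\in\mathcal O_*$ within distance $\varrho$ of $p$, and $\varepsilon<\varrho/2$ such that $B(p',2\varepsilon)$ is controlled.

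Let $d$ be the distance from $p'$. Apply (5.6) to $e^\varphi\chi u$, where $\chi=1$ on $\{2\varepsilon\le d\le2\varrho\}$ and $\chi$ is supported in $\{\varepsilon<d<3\varrho\}$. Since $\varphi_0$ is strictly decreasing in $d$,
$$\|u\|_{H^1(B(p',\varrho))}\le Ce^{C\lambda}\big(\|f\|_0+\|u\|_{H^1(B(p',2\varepsilon))}\big)+C\lambda e^{-c\lambda}\|u\|_1 .$$
Take $\lambda$ to be a large multiple of $\langle\sigma\rangle$. Then use the control of the small ball with a still larger $b$. This shows that $B(p',\varrho)$ is controlled, so $p\in\mathcal O_*$.

Hence $\mathcal O_*=X^\circ$, and a finite covering completes the proof. ∎

### 5.4 Proof of Proposition 5.1

We first record a compactness statement. Suppose that $\omega_i\to\sigma\in\mathbb R$ with $\operatorname{Im}\omega_i\ge0$, that $\|u_i\|_1=1$, and that $\limsup\|P(\omega_i)u_i\|_0\le\varepsilon$. By interior elliptic estimates, a subsequence converges weakly in $H_b^1$ and strongly in $H^1(\mathcal K)$. By Proposition 4.2, the limit $u$ satisfies
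$$\|P(\sigma)u\|_0\le\varepsilon,\qquad 1\le C\langle\sigma\rangle^2(\varepsilon+\|u\|_1). \tag{5.7}$$

*Small real frequencies.* If $\sigma=0$ and $\varepsilon=0$, then (5.7) gives a nonzero $u\in H_b^1$ with $Lu=0$. By density $q(u)=0$, which contradicts Lemma 2.5. So there is $\sigma_0>0$ such that $\|u\|_1\le C\|P(\sigma)u\|_0$ for real $|\sigma|\le\sigma_0$.

*Other real frequencies.* For $|\sigma|\ge\sigma_0$, combine Proposition 4.2 with Lemma 5.3 and take $b$ large. We conclude that, for all real $\sigma$,
$$\|u\|_1\le Ce^{C|\sigma|}\|P(\sigma)u\|_0 . \tag{5.8}$$

*Complex frequencies.* Suppose the proposition fails with constant $C'$ at some $\Lambda$. Then (5.7) holds with $|\sigma|\le\Lambda$ and $\varepsilon=(C'e^{C'\Lambda})^{-1}$. Together with (5.8) this gives $1\le C\Lambda^2e^{C\Lambda}\varepsilon$. That is false if $C'$ is large, uniformly in $\Lambda\geq1$. ∎

## 6 Proof of the main theorem

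Let $\zeta(\tau)$ be smooth, with $\zeta=0$ for $\tau\le1/2$ and $\zeta=1$ for $\tau\ge1$. Set
$$\Psi=\zeta\phi,\qquad \mathcal F=\mathcal P\Psi,\qquad \Theta(\tau)=\int_0^\tau\Psi\,d\tau' ,$$
all extended by zero to $\tau<0$. The source $\mathcal F$ is smooth and supported in $0\le\tau\le1$. Local-in-time estimates and (2.2) give
$$\sup_\tau\|\mathcal F\|_0\le C\mathcal D_0,\qquad \sup_\tau E[T^s\Psi]^{1/2}\le C_s\mathcal D_s . \tag{6.1}$$

### 6.1 Decay of the energy

The case $s=0$ follows from (2.2), so let $s\ge1$.

For $\omega=\sigma+i\epsilon$ with $\epsilon>0$, the transform $\hat\Psi(\omega)=\int e^{i\omega\tau}\Psi\,d\tau$ lies in $H_b^1$. It solves $P(\omega)\hat\Psi=\hat{\mathcal F}$, and $\|\hat{\mathcal F}\|_0\le C\mathcal D_0$.

Let $k$ be a Schwartz function whose Fourier transform is supported in $[-1,1]$ and equals $1$ near $0$. Put $k_\Lambda(\tau)=\Lambda k(\Lambda\tau)$ and $\Psi_\Lambda=k_\Lambda*\Psi$. Proposition 5.1 and Plancherel's theorem bound $\int E[k_\Lambda*(e^{-\epsilon\tau}\Psi)]\,d\tau$ uniformly for $\epsilon\le\epsilon_\Lambda$. Let $\epsilon\to0$, using (6.1) and Fatou's lemma. We obtain the integrated local energy decay estimate
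$$\int_{\mathbb R}E[\Psi_\Lambda]\,d\tau\le Ce^{C\Lambda}\mathcal D_0^2 .$$

The function $k$ has integral one and all its higher moments vanish. So Taylor's formula and (6.1) give $E[\Psi-\Psi_\Lambda]\le C_s\Lambda^{-2s}\mathcal D_s^2$.

The energy of $\phi$ is nonincreasing. Hence, for $\tau\ge2$,
$$E[\phi](\tau)\le\frac2\tau\int_{\tau/2}^\tau E[\Psi]\,d\tau'\le C_s\big(\tau^{-1}e^{C\Lambda}+\Lambda^{-2s}\big)\mathcal D_s^2 .$$
For large $\tau$, choose $\Lambda=(\log\tau)/(2C)$. This proves part 1.

### 6.2 The time integral

For $\tau\ge1$, the function $\mathcal P\Theta=\int_0^1\mathcal F\,d\tau'=:f_\infty$ does not depend on time. By (2.2), the quantity
$$E[\Theta](\tau)+2\operatorname{Re}\int_Xf_\infty\,\overline{\Theta(\tau)}\,\mu+2\int_1^\tau\!\!\int_{\partial X}|\phi|^2\,dA\,d\tau'$$
is constant. By Lemma 2.5, its first two terms together are at least $c\|\Theta\|_1^2-C\|f_\infty\|_0^2$.

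This proves part 2; the interval $[0,1]$ is covered by the trace theorem. It also shows that $\sup_\tau\|\Theta\|_1\le C\mathcal D_0$.

### 6.3 Pointwise decay

In this subsection each constant contains a factor $\mathcal D_{s'}$ for a suitable $s'$. Since $T$ commutes with the equation, we may take $i=0$.

Apply part 1 to the time derivatives of $\phi$ and use elliptic regularity. On compact subsets of $X^\circ$, every derivative of $\Psi$ is then $O((\log\tau)^{-s})$ for every $s$. By Section 6.2 and elliptic regularity, every derivative of $\Theta$ is bounded there.

It remains to treat the collars. Let $\chi(r)=1$ on $[0,r_0/2]$ and $\chi=0$ near $r_0$. Define
$$F=\widetilde{\mathcal P}(\chi m^{1/2}\Theta),\qquad\text{so that}\qquad \chi m^{1/2}\Psi=\mathcal G(\partial_vF).$$
The source $F$ is the sum of $\chi m^{1/2}\mathcal P\Theta$ and a commutator term supported away from the boundary. So in every $C^l$ norm, $F$ is bounded and $\partial_vF$ is $O((\log v)^{-s})$.

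Fix a large $v_1$ and a length $1\le\ell\le v_1/4$. Let $\zeta_\ell(v)=1$ for $v\le v_1-2\ell$ and $\zeta_\ell(v)=0$ for $v\ge v_1-\ell$. Choose it so that all derivatives of $\zeta_\ell$ are $O(1/\ell)$. Then
$$\chi m^{1/2}\Psi=\partial_v\mathcal G(\zeta_\ell F)-\mathcal G(\zeta_\ell'F)+\mathcal G\big((1-\zeta_\ell)\partial_vF\big).$$

Split each source into pieces supported in time intervals of length two, and apply Proposition 4.4 to each piece. Pieces supported after $v_1$ do not contribute at $v=v_1$. There we obtain
$$\begin{aligned}|B(\chi m^{1/2}\Psi)|&\le C\sum_{j\ge\ell}j^{-1-\eta}+\frac C\ell\sum_{1\le j\le3\ell}j^{-\eta}+C\ell\,(\log v_1)^{-s}\\&\le C\ell^{-\eta}+C\ell\,(\log v_1)^{-s}.\end{aligned}$$
Choose $\ell=(\log v_1)^{s/2}$. Since $s$ is arbitrary, this gives decay faster than every power of $1/\log v_1$.

Finally, b-derivatives at fixed $v$ and at fixed $\tau$ differ by smooth multiples of $T$. This proves part 3 and completes the proof of Theorem 3.1. ∎

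## Appendix A. The examples

In each example the exterior has an invariant time function $t$. Near each end we exhibit a coordinate $v=t\pm r_*(\rho)$ in which $\bar g$ is smooth and $\bar g^{-1}(dv,d\rho)>0$.

For large $C$, the covector $d(v-C\rho)$ is timelike near the boundary. It differs from $dt$ by the differential of a function of $\rho$. Cutting off that difference produces convex combinations of timelike covectors, and hence a global $\tau$ satisfying (A1). The tensor $G_0$ does not depend on this choice.

**Majumdar–Papapetrou** [HH]. The metric is
$$g=-\mathcal U^{-2}dt^2+\mathcal U^2|dx|^2,\qquad \mathcal U=1+\sum_j\frac{M_j}{|x-x_j|},\qquad M_j>0 .$$

Near $x_j$ let $\rho=|x-x_j|$. In polar coordinates, $\mathcal U^2-M_j^2\rho^{-2}-c_j\rho^{-1}$ is smooth up to $\rho=0$ for a suitable constant $c_j$. With $dv=dt+(M_j^2\rho^{-2}+c_j\rho^{-1})d\rho$, we get
$$g^{-1}=O(1)\,\partial_v^2+2(1+O(\rho))\,\partial_v\partial_\rho+(\rho\,\mathcal U)^{-2}\big((\rho\partial_\rho)^2+\mathring\gamma^{-1}\big),$$
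with smooth coefficients. This gives (A3) and (A4). Since $\Box_g\rho=2/(\rho\,\mathcal U^2)$, condition (2.1) holds with $\kappa=M_j^{-2}$.

At infinity take $\rho=1/|x|$ and $v=t-|x|-2(\sum M_j)\log|x|$. Then $\rho^{-2}g^{-1}$ has the same form, with $\mathcal U^{-2}$ in place of $(\rho\,\mathcal U)^{-2}$. This is (A2).

**BMPV** [BMPV]. Let $\sigma_i$ be the standard left-invariant forms on $\mathbb S^3$, with dual frame $e_i$. The metric is
$$g=-\mathcal U^{-2}\Big(dt+\frac J{2R^2}\sigma_3\Big)^2+\mathcal U\Big(dR^2+\frac{R^2}4\sum\sigma_i^2\Big),\qquad \mathcal U=1+\frac M{R^2},\qquad J^2<M^3 .$$

Put $\rho=R^2$ and $W=((\rho+M)^3-J^2)^{1/2}$. Then $g^{-1}(dt,dt)=-W^2/(\rho^2(\rho+M))<0$. Near the horizon, set $dv=dt+W\,d\rho/(2\rho^2)$ and shift the Hopf angle by $\int J\,d\rho/(W\rho)$. This gives
$$g^{-1}=\frac4{\rho+M}\Big[W\partial_v\partial_\rho+\Big(\rho\partial_\rho+\frac JWe_3\Big)^2+\sum e_i^2\Big].$$
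So (A3) and (A4) hold. Condition (2.1) follows from $\Box_g\rho=8\rho/(\rho+M)$, because $z$ is constant.

At infinity, (A2) holds with defining function $1/R$ and $v=t-R$. Indeed, in Cartesian coordinates the metric differs from Minkowski by $R^{-2}$ times a smooth function of $1/R$ and the angles.

**Extremal Myers–Perry** [MP]. Use Boyer–Lindquist coordinates with direction cosines $\mu_i$, and set
$$\Pi=\prod_i(r^2+a_i^2),\qquad F=1-\sum_i\frac{a_i^2\mu_i^2}{r^2+a_i^2},\qquad \Delta=\Pi-Mr^\epsilon ,$$
where $\epsilon=1$ for even $n$ and $\epsilon=2$ for odd $n$.

Extremality means that $\Delta$ has a multiple zero $r_+>0$. The function $\Pi r^{-\epsilon}$ is strictly convex in $\log r$, with positive second derivative. So this zero is exactly double, and $\Delta>0$ for $r>r_+$.

The standard ingoing coordinates, with $dv=dt+(\Pi/\Delta)\,dr$, show that $r=r_+$ is a smooth degenerate Killing horizon as in (A3).

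The slices $\{t=\mathrm{const}\}$ carry the Riemannian metric $(\Pi F/\Delta)\,dr^2+\gamma_r$. Here $\gamma_r$ is a family of metrics on the sphere, smooth up to $r_+$, with $\gamma_r=r^2(\mathring\gamma+O(r^{-2}))$. The shift vector is a combination of the $\Phi_i$ with coefficients $O(r^{1-n})$. On covectors annihilating the $\Phi_i$ we therefore have
$$G_0=\Omega^{-2}\Big(\frac\Delta{\Pi F}\,\partial_r^2+\gamma_r^{-1}\Big),$$
which gives (A4).

At infinity take $dv=dt-(\Pi/\Delta)\,dr$. Then $g^{-1}(dv,dv)=F^{-1}-1=O(r^{-2})$. All coefficients are rational in $r$, and (A2) follows with $\rho=1/r$.

Finally, the volume density is $\Pi Fr^{1-\epsilon}$ times a function of the angles. Hence $\Box_gr=r^{\epsilon-1}(\Pi F)^{-1}(r^{1-\epsilon}\Delta)'$. Thus (2.1) holds with $\rho=r-r_+$, $z=1/F$ and $\kappa=\Delta''(r_+)/(2\Pi(r_+))$.

## Appendix B. Sharpness

By scaling, take two unit masses at heights $x_3=\pm1/2$ on the axis. Let $\varrho$ be the distance from the axis.

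On the plane $x_3=0$ we have $\mathcal U=1+2/R$ with $R^2=\varrho^2+1/4$. There
$$\partial_\varrho\log(\varrho\,\mathcal U^2)=\frac{R^3-2R^2+1}{\varrho R^2(R+2)},\qquad \partial_3^2\,\mathcal U=\frac{2(3/4-R^2)}{R^5}.$$
Using also the reflection symmetry, we see that $\varrho\,\mathcal U^2$ has a nondegenerate local maximum on the circle $R=1$. Choose a solid torus $\mathcal O$ on whose closure $\mathcal W=(\varrho\,\mathcal U^2)^{-2}$ attains its minimum $\mathcal W_0$ only on that circle.

The wave equation is $\mathcal U^4\partial_t^2\psi=\Delta\psi$. Let $\omega_l^2$ be the lowest Dirichlet eigenvalue of $-\mathcal U^{-4}\Delta$ on $\mathcal O$ among functions with azimuthal number $l$. Let $w_l$ be a normalized eigenfunction. With $\Delta'$ the part of $\Delta$ in $(\varrho,x_3)$,
$$-\Delta'w_l+\mathcal U^4(l^2\mathcal W-\omega_l^2)w_l=0 .$$
The Rayleigh quotient gives $\omega_l^2/l^2\to\mathcal W_0$.

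Let $\chi\in C_c^\infty(\mathcal O)$ be axisymmetric and equal to $1$ near the circle. Test the equation with $e^{2l\varphi}\bar w_l$, where $\varphi\ge0$ is axisymmetric, has small gradient, vanishes near the circle and is positive on $\operatorname{supp}d\chi$. This is Agmon's estimate, and it gives $\|w_l\|_{H^1(\operatorname{supp}d\chi)}\le Ce^{-cl}$.

Hence $\phi_l=\phi_*e^{-i\omega_lt}\chi w_l$ satisfies
$$\|\mathcal P\phi_l\|_0\le Ce^{-cl},\qquad E[\phi_l]^{1/2}\ge cl .$$
By elliptic regularity, its data have $\mathcal D_s\le C_sl^{s+1}$.

Let $\phi$ be the solution with the same data. By (2.2), $E[\phi-\phi_l](\tau)^{1/2}\le C\tau e^{-cl}$. Taking $l$ to be the integer part of a large multiple of $\log\tau$ gives
$$E[\phi](\tau)^{1/2}\ge c_s(\log\tau)^{-s}\,\mathcal D_s .$$
This completes the proof of Proposition 3.3. ∎
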